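# The real vanishing viscosity limit on a half line: BV estimates near boundary layers of arbitrary amplitude

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the hyperbolic–parabolic system
$$E(u^\varepsilon)u^\varepsilon_t+A(u^\varepsilon,\varepsilon u^\varepsilon_x)u^\varepsilon_x=\varepsilon B(u^\varepsilon)u^\varepsilon_{xx},\qquad x>0 .$$
The matrix $B$ may be singular and the boundary may be characteristic. Neither conservation form nor genuine nonlinearity is required.

We take a spectrally stable boundary layer of any amplitude and perturb it by initial and boundary data of small total variation, smoothed at the scale $\varepsilon$. We prove total variation and $L^1$ stability estimates that are uniform in time and in $\varepsilon$, and we prove that the whole family $u^\varepsilon$ converges. Constant states always satisfy the stability condition. In particular, we obtain the inviscid limit, past shock formation, for the Navier–Stokes–Fourier equations with inflow, outflow or wall conditions.

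## 1 Introduction

This paper concerns the behaviour as $\varepsilon\to0^+$ of
$$
\begin{cases}
E(u^\varepsilon)u^\varepsilon_t+A(u^\varepsilon,\varepsilon u^\varepsilon_x)u^\varepsilon_x=\varepsilon B(u^\varepsilon)u^\varepsilon_{xx}, & t,x>0,\quad u^\varepsilon\in\mathbb R^N,\\
\mathcal Bu^\varepsilon(t,0)=g^\varepsilon(t),\qquad u^\varepsilon(0,x)=u_0^\varepsilon(x).
\end{cases}\tag{1.1}
$$
The map $\mathcal B$ selects the components that can be prescribed at the boundary.

Bianchini and Spinolo [7] described the limit of (1.1) for constant data. They assumed a uniform bound on the total variation together with convergence, uniform $L^1$ stability, and finite propagation speed. Our purpose is to prove these properties, for general data of small variation and also in the presence of a large boundary layer.

Let $\bar U(x/\varepsilon)$ be a steady layer, possibly constant, which satisfies an Evans function condition. For perturbations of total variation $\delta\ll1$, Theorem 6.1 gives, for all $t\ge0$ and $\varepsilon>0$,
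$$
\operatorname{TotVar}\{u^\varepsilon(t)-\bar U(\cdot/\varepsilon)\}\le C\delta,\qquad
\|u^\varepsilon(t)-\tilde u^\varepsilon(t)\|_{L^1}\le C\big(\|u_0-\tilde u_0\|_{L^1}+\|g-\tilde g\|_{L^1}\big).
$$
The whole family converges, and for constant data the limit is self-similar. For conservative systems, the flux of the limit at $x=0$ is that of a viscous layer. Thus a spectral condition on a single profile controls all nearby solutions, whatever their pattern of shocks and reflected waves.

There are two restrictions.

* The data are smoothed at the viscous scale.
* The hyperbolic block has a single speed, which has a strict sign or vanishes identically.

The second restriction allows gas dynamics with inflow, outflow or a wall. It excludes flows that switch between inflow and outflow, and some of the systems allowed in [7]. We do not derive again the explicit parametrization of the boundary Riemann solver given there.

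### 1.1 Overview of the paper

**Section 2: hypotheses.** We state the assumptions and check them for constant states and for gas dynamics.

**Section 3: preliminary results.** Derivatives of solutions of the linearized equation are bounded by local averages of the solution. This removes every difficulty caused by loss of derivatives.

**Section 4: estimates on the line.** Up to integrable errors, we replace the flux $E^{-1}(A-B\partial_x)$ by a bounded nonlocal operator and diagonalize it in a Banach algebra. Each resulting scalar equation is a small perturbation of the renewal equation of a random walk. The perturbation has no sign, so there is no maximum principle. The key Lemma 4.2 shows that the length of the vector (density, flux) is nevertheless dissipated. Applying that lemma to an antisymmetric product of two solutions gives the interaction estimates.

**Section 5: estimates on the half line.** The boundary acts as a localized source, which is not small. We control it by the spectral condition and obtain the uniform estimates (Theorem 5.1).

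**Section 6: the hyperbolic limit.** For Riemann data, an infinite family of approximate conservation laws determines all the moments of the limit. General data are then treated by a semigroup argument.

### 1.2 Earlier work

For $B=I$, uniform BV estimates are due to Bianchini and Bressan [6]; see [1] for the boundary problem. Haspot and Jana [15] treat the Cauchy problem for an invertible $B$ commuting with $A$. For the barotropic Navier–Stokes equations, convergence to small BV solutions was obtained by relative entropy methods, without viscous BV bounds, in [10] on the line and in [19] for wall and subsonic outflow conditions. Ancona, Marson and Spinolo [2] construct by front tracking hyperbolic solutions that satisfy the boundary condition suggested by physical viscosity.

For general systems with a boundary, convergence was proved while the limit is smooth [12, 13, 14, 22]. The role of the Evans function for large layers is established in [13, 14, 21]. The condition is studied for isentropic gases in [11], and it can fail [23].

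We use the following ideas from earlier work.

* The length functional and the antisymmetric interaction terms come from [5, 6], and the transversal estimate uses Glimm's potential.
* Lemma 3.1 is a pointwise analogue of the damping estimates in [21]. Its proof uses the familiar effective velocity of compressible flow.
* The auxiliary damping in Lemma 4.3 resembles the feedback term of [3].
* The final uniqueness argument follows [9, 6].

## 2 Hypotheses

### 2.1 The system

All coefficients are smooth. We write $u=(u_1,u_2)\in\mathbb R^{N-r}\times\mathbb R^r$, with $1\le r\le N$. Conditions on the first block are void if $r=N$.

**Hypothesis 1.** *The matrix $E=\operatorname{diag}(E_1,E_2)$ is symmetric and positive definite, $B=\operatorname{diag}(0,b)$ with $b+b^T>0$, and $A(u,0)$ is symmetric. The blocks $A_{11},A_{12}$ depend only on $u$, and $A_{11}=\alpha(u)E_1(u)$ for a scalar function $\alpha$.*

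This is the normal form of [17], with the single speed condition of [8]. Put $\mathsf A=E^{-1}A$ and $\mathsf B=E^{-1}B=\operatorname{diag}(0,\mathsf b)$. We fix a state $u^*$, and a star denotes evaluation at $(u^*,0)$.

**Hypothesis 2.** *The eigenvalues $\lambda_1<\dots<\lambda_N$ of $\mathsf A^*$ are simple, and no eigenvector lies in $\ker\mathsf B^*$.*

One eigenvalue may vanish. Let $r_j,l_j$ be dual right and left eigenvectors. The hypotheses imply that $A_{21}^*$ is injective. By the theorem of Shizuta and Kawashima [24],
$$\big|e^{-t(ik\mathsf A^*+k^2\mathsf B^*)}\big|\le Ce^{-ctk^2/(1+k^2)},\qquad k\in\mathbb R,\ t\ge0.\tag{2.1}$$
For small $\xi$, the eigenvalues of $\mathsf A^*-\xi\mathsf B^*$ are
$$\lambda_j(\xi)=\lambda_j-\beta_j\xi+O(\xi^2),\qquad \beta_j=\langle B^*r_j,r_j\rangle/\langle E^*r_j,r_j\rangle>0 .$$
Consequently,
$$\det(\mathsf A^*-\xi\mathsf B^*)\ \text{has no zero on }i\mathbb R,\text{ except possibly a simple zero at }0.\tag{2.2}$$

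### 2.2 The boundary layer

**Hypothesis 3.** *The profile $\bar U$ solves $A(\bar U,\bar U')\bar U'=B(\bar U)\bar U''$ on $[0,\infty)$. The function $\bar U-u^*$ and its derivatives decay at a common exponential rate. One of the following holds:*

* (a) $r=N$;
* (b) $\inf\alpha(\bar U)>0$ (*inflow*);
* (c) $\sup\alpha(\bar U)<0$ (*outflow*);
* (d) $\alpha\equiv0$ *and* $\bar U\equiv u^*$ (*wall*).

We set $\mathcal Bu=u$ in cases (a), (b), and $\mathcal Bu=u_2$ in cases (c), (d). Let $\bar g=\mathcal B\bar U(0)$. Write
$$\mathbb A[u]=\mathsf A(u,u_x)-\mathsf B(u)\partial_x,\qquad \mathcal N(u)=u_t+\mathbb A[u]u_x .$$
Let $\mathcal P_u$ be the linearization of $\mathcal N$ at $u$, and put $\bar{\mathcal P}=\mathcal P_{\bar U}=\partial_t-\mathcal L$.

**Hypothesis 4.** *A smooth function $Z$ with $\mathcal BZ(0)=0$ vanishes identically in each of the following cases:*

1. $Z\in H^\infty(0,\infty)$ *and* $\mathcal LZ=\tau Z$, *where* $\operatorname{Re}\tau\ge0$, $\tau\ne0$;
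2. $\mathcal LZ=0$ *and* $Z$ *has a limit at infinity in* $\operatorname{span}\{r_j:\lambda_j\ge0\}$.

**Lemma 2.1.** *If $\bar U\equiv u^*$, then Hypotheses 1–3 imply Hypothesis 4.*

*Proof.* We omit the stars. The boundary condition gives $BZ(0)=B^TZ(0)=0$ and $\langle AZ(0),Z(0)\rangle\le0$.

In the first case, the energy identity gives $Z_2'=0$, so $Z_2=0$. Then $A_{21}Z_1'=0$, and $Z=0$.

For the second case we use the transversality argument of [4, 7]. The function $y=Z-Z_\infty$ decays exponentially and solves $By'=Ay$. Hence $\langle Z(0),Ay(0)\rangle=0$, and
$$0\le\langle AZ_\infty,Z_\infty\rangle=\langle AZ(0),Z(0)\rangle-2\int_0^\infty\langle By',y'\rangle\le0 .$$
Thus $AZ_\infty=0$ and $y_2=0$. Since $\ker A\cap\ker B=0$, we get first $y=0$ and then $Z_\infty=Z(0)=0$. ∎

### 2.3 Example

Consider the Navier–Stokes–Fourier equations for density, velocity and temperature $(\rho,v,\mathsf T)$. Assume $p_\rho,e_{\mathsf T}>0$, and let the viscosity $\mu$ and the conductivity $k$ be smooth positive functions of $(\rho,\mathsf T)$. The equations have the form (1.1) with
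$$
E=\operatorname{diag}\Big(\frac{p_\rho}{\rho},\rho,\frac{\rho e_{\mathsf T}}{\mathsf T}\Big),\quad
A(u,0)=vE+\begin{pmatrix}0&p_\rho&0\\p_\rho&0&p_{\mathsf T}\\0&p_{\mathsf T}&0\end{pmatrix},\quad
B=\operatorname{diag}\Big(0,\mu,\frac k{\mathsf T}\Big).
$$
Here $\alpha=v$. All the hypotheses hold at every constant state with $v^*\ne0$, sonic states included.

In Lagrangian coordinates the term $vE$ disappears, and every constant state falls under case (d). This is a wall or piston with prescribed velocity and temperature. The boundary is then characteristic.

## 3 Preliminary results

Until Section 6 we take $\varepsilon=1$. We write $p=(t,x)$ and work in $t\le T$, with $x$ on the line or the half line. No constant in Sections 3–5 depends on $T$. Put
$$|z|_j=\sum_{|\iota|\le j}|\partial_{t,x}^\iota z|,\qquad \|z\|_j=\iint|z|_j,\qquad k_\theta(p)=e^{-\theta|p|}\mathbf 1_{t\ge0}.$$

The reference operator is $\bar{\mathcal P}$ on the half line and $\mathcal P^0=\partial_t+\mathsf A^*\partial_x-\mathsf B^*\partial_x^2$ on the line. Consider an operator
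$$\mathcal Q=\partial_t+\mathsf A\partial_x-\mathsf B\partial_x^2+\mathsf C$$
whose coefficients are smooth with bounded derivatives. We call it *admissible* if $\mathsf B=\operatorname{diag}(0,\mathsf b)$ and $\mathsf A_{11}=\alpha I$, with $\alpha\equiv0$ in case (d). We call it *$\delta_0$-close of order $j$* if each coefficient differs from the reference one by a function $f$ with $|f|_j\le\delta_0$. In the first $N-r$ rows we also require $|f_x|_j\le\delta_0$.

Let $\mathfrak m_j$ be the measure $|\mathcal Qz|_{j+3}\,dp$. On the half line we add to it the boundary measure $\sum_{i\le j+3}|\partial_t^i\mathcal Bz(t,0)|\,dt$.

**Lemma 3.1.** *Given $j\ge1$, there are $\theta,\delta_0,C>0$ such that, if $\mathcal Q$ is admissible and $\delta_0$-close of order $j$, and $z$ is bounded with its derivatives, then*
$$|z|_j+|z_x|_j\le C\,k_\theta*(|z|+\mathfrak m_j).\tag{3.1}$$

*Proof.* Fix $p$ and let $[f]=\sup_{t'\le t}e^{-\theta|p-p'|}|f(p')|$. Put $M_{-1}=[z]$ and $M_i=[\,|z|_i+|z_x|_i\,]$. Let $\mathfrak s$ be the same norm of the derivatives of order at most $j+1$ of $\mathcal Qz$ and $\mathcal Bz(\cdot,0)$. We show that $M_i\le C(M_{i-1}+\mathfrak s)$ for $0\le i\le j$. The symbol $O$ refers to $[\,\cdot\,]$.

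The function $Z=\partial_t^iz_2$ satisfies $Z_t-\mathsf bZ_{xx}=O(M_i+\mathfrak s)$, with Dirichlet data that are $O(\mathfrak s)$ in $C^1$. The local $W^{2,1}_q$ estimate for parabolic systems, with $q>3$ [18, Ch. VII], bounds the Hölder norms of $Z$ and $Z_x$ on backward unit rectangles by $O(M_i+\mathfrak s)$. By interpolation, for any $\epsilon>0$,
$$[Z]+[Z_x]\le\mathfrak R:=\epsilon M_i+C_\epsilon(M_{i-1}+\mathfrak s).$$
The other derivatives of $z_2$ that occur in $M_i$ but not in $M_{i-1}$ contain $\partial_x^2$. They are $O(M_{i-1}+\mathfrak s)$ by the parabolic equation.

The transport equation reduces the derivatives of $z_1$ to $\partial_x^{i+1}z_1$, up to $O(\mathfrak R)$. In case (b) it also gives $\partial_x^{i+1}z_1=O(\mathfrak R)$ at $x=0$, because $\partial_t^{i+1}z_1$ is prescribed there. Now put
$$y=\partial_x^{i+1}z_1+\mathsf A_{12}\mathsf b^{-1}\partial_x^iz_2 .$$
Combining the two equations, we find
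$$y_t+\alpha y_x+\big(\mathsf A_{12}\mathsf b^{-1}\mathsf A_{21}+(i+1)\alpha_x+\mathsf C_{11}\big)y=O(\mathfrak R).$$
The matrix in parentheses is $(E_1^{-1}A_{21}^Tb^{-1}A_{21})^*+O(\delta_0)+O(e^{-cx})$. The first term is positive for the scalar product defined by $E_1^*$. The last one occurs only if $|\alpha|\ge c$, and then its integral along a characteristic is bounded. Duhamel's formula along characteristics gives $[y]\le C\mathfrak R$ for small $\theta$. Hence $M_i\le C\mathfrak R$, and we take $\epsilon$ small.

Finally, local Sobolev and interpolation inequalities give $\mathfrak s\le Ck_\theta*\mathfrak m_j(p)$ and $M_{-1}\le\epsilon M_1+C_\epsilon k_\theta*|z|(p)$. ∎

If $\mathcal Bz=0$ at the boundary and $|\varphi'|\le1$, integration by parts gives
$$\frac d{dt}\int e^{2\varphi(x)}\langle E(\bar U)z,z\rangle\,dx\le C\int e^{2\varphi(x)}\big(|z|^2+|\mathcal Qz|^2\big)dx.\tag{3.2}$$
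On the line one uses $E^*$. Lifting the boundary data and using (3.1), we obtain, for $z$ vanishing in the remote past,
$$|z|_j(p)\le C\int_{t'\le t}e^{C(t-t')-c|x-x'|}\,d\mathfrak m_j(p').\tag{3.3}$$

We also use the classical local theory, obtained by solving alternately the parabolic and the transport equation. For smooth data with bounded derivatives, compatible to all orders, the linear problems above have unique smooth solutions. Problem (1.1) has a unique local solution with bounded derivatives. It depends smoothly on parameters, and it continues while $u-\bar U$ stays small in $C^3$.

Only finitely many derivatives will be used, and their number does not depend on the small parameters. We fix $\theta$ accordingly. We also require that $\bar U-u^*$ and its derivatives be $O(e^{-3\theta x})$, and that the determinant in (2.2) have no zero with $0<|\operatorname{Re}\xi|\le3\theta$. From now on, *close* means admissible and $\delta_0$-close of a sufficiently high fixed order.

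## 4 Estimates on the line

In this section, solutions are defined on $\Sigma=(-\infty,T]\times\mathbb R$, vanish for $t\le-3$, and are integrable with the derivatives that occur.

### 4.1 An algebra of operators and a random walk

A vector is *forward* if its time component is nonnegative. A *forward measure* is a measure on $\{t\ge0\}$ with some finite exponential moment. We identify it with a convolution operator, and write $\hat\mu(\tau,\xi)=\int e^{-\tau t-\xi x}d\mu$.

For $\eta>0$, let $\mathfrak A$ consist of the operators $\mu+K$, where $\mu$ is a forward measure and $K$ has a kernel satisfying
$$|K(p,p')|+|\nabla_pK(p,p')|\le k(p-p'),\qquad \operatorname{supp}k\subset\{t\ge0\}.$$
It is a Banach algebra for the norm
$$\int e^{\eta|q|}d|\mu|+\inf_k\big(\|e^{\eta|\cdot|}k\|_{L^1}+\|e^{\eta|\cdot|}k\|_{L^\infty}\big).$$
Its elements are causal, and they act on $L^1(\Sigma)$ and $W^{1,1}(\Sigma)$.

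**Lemma 4.1.** *Fix a family $j$. For small $\gamma>0$, let $M=(\gamma+\partial_t+\lambda_j\partial_x)^{-1}$. There are a probability density $\Pi$ on $\{t>0\}$ and a forward measure $\Lambda^\circ$ with the following properties.*

1. *One has $M(\partial_t+\lambda_j\partial_x+\partial_x\Lambda^\circ)=1-\Pi$ and $\int\Pi\,dx=\gamma e^{-\gamma t}$.*
2. *If $\phi$ is bounded with compact support in $\{t\ge0\}$, then $|\phi|+|\phi*\Lambda^\circ|\le C_{\phi,\gamma}\Pi$.*
3. *One has $\int e^{c\gamma|q|}d|\Lambda^\circ|\le C\sqrt\gamma$. On the curve $\tau=-\xi\lambda_j(\xi)$, one has $\lambda_j+\hat\Lambda^\circ=\lambda_j(\xi)+O(\xi^{30})$. In particular $\hat\Lambda^\circ(0)=0$.*
4. *For forward $h$ with $|h|\le1$, one has $\delta_h-1=\mu_1^h(1-\Pi)+\mu_2^h\Lambda^\circ$. The forward measures $\mu_i^h$ have an exponential moment bounded uniformly in $h$.*

*Proof.* We use the coordinates $(\gamma t,\sqrt\gamma(x-\lambda_jt))$. The curve becomes $\tau=\tau_\gamma(\xi)=\beta_j\xi^2+O(\sqrt\gamma\xi^3)$. Expand
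$$e^{-\tau_\gamma(\xi)t-\xi x}=\sum_iH_i^\gamma(t,x)\xi^i .$$
The polynomial $H^\gamma_i$ has degree $i$ in $x$. Let $\mathcal C$ be the convex set of functions $\pi(t,x)$, $t\ge0$, that are probability densities in $x$, are comparable to $e^{-|x|}$, and satisfy $\pi_t=O(e^{-|x|})$. Consider the map
$$\mathcal C\ni\pi\mapsto\Big(\iint e^{-t}\pi H_i^\gamma\Big)_{i=1}^{30}.$$

For $\gamma=0$, the origin is interior to its image. Otherwise a nontrivial combination $H$ of $H_1^0,\dots,H^0_{30}$ satisfies $\iint e^{-t}\pi H\ge0$ on $\mathcal C$. By approximation, this holds for small compactly supported perturbations, with zero $x$-mean, of the kernel of $\partial_t-\beta_j\partial_x^2$. That kernel itself gives the value $0$. Hence $H$ does not depend on $x$, which is impossible.

The origin therefore lies inside a simplex with vertices in the image, and this persists for small $\gamma$. We obtain $\pi\in\mathcal C$, with uniform constants, which is mapped to $0$. Set
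$$\Pi=e^{-t}\pi,\qquad \Lambda^\circ=(1+\partial_t)\Big[\mathbf 1_{t>0}\,e^{-t}\Big(\mathbf 1_{x>0}-\int_{-\infty}^x\pi\Big)\Big].$$
Then $\partial_t+\partial_x\Lambda^\circ=(1+\partial_t)(1-\Pi)$ and $|\Lambda^\circ|\le C(\delta(t)+e^{-t})e^{-|x|}$. Moreover $1-\hat\Pi=O(\xi^{31})$ on the curve. Returning to the original coordinates multiplies $\Lambda^\circ$ by $\sqrt\gamma$. This proves 1–3.

For 4, let $J$ be the ideal of forward measures generated by $1-\Pi$ and $\Lambda^\circ$. Let $\phi\in C_c^\infty(\{t>0\})$. The last operator identity shows that $\partial_t\phi\in J$. Let $\bar\Lambda=\delta(t)\otimes\int\Lambda^\circ dt$. Since $\Lambda^\circ-\bar\Lambda$ is the time derivative of a forward measure, $\phi*\bar\Lambda\in J$.

The transform of $\bar\Lambda$ is $(1-\hat\Pi(0,\xi))/\xi$. In a thin strip around $i\mathbb R$, the numerator has a double zero at $0$, has no other zero, and tends to $1$ at infinity. So for $\phi_1\in C_c^\infty(\mathbb R_x)$, the function $\xi^2\hat\phi_1/(1-\hat\Pi(0,\xi))$ is the transform of an exponentially decaying function. Thus both first derivatives of $\Phi=\phi_1*\phi$ belong to $J$. Integrating them, we get $(\delta_h-1)\Phi\in J$, with uniform bounds.

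Choose $\Phi$ so that $\|\Pi-\Phi*\Pi\|_{L^1}<1/2$. Then $1-\Pi+\Phi\Pi$ has a forward inverse, and
$$\delta_h-1=(1-\Pi+\Phi\Pi)^{-1}\big[(\delta_h-1)(1-\Pi)+\Pi(\delta_h-1)\Phi\big].\qquad∎$$

We fix $\gamma$ so that the measures $\Lambda_j^\circ$ are small compared with the gaps between the $\lambda_j$.

### 4.2 The scalar estimate

**Lemma 4.2.** *Let $\eta$ be small, and let $K\in\mathfrak A$ be a scalar kernel of norm at most $\eta^{10}$. Let $f_1,f_2$ take values in a Euclidean space, and suppose that $F=(f_1,f_2)$ satisfies*
$$f_2=(\Lambda^\circ+K)f_1,\qquad F_t+\big((\lambda_j+\Lambda^\circ+K)F\big)_x=S.$$
*Let $\omega$ be positive and bounded on $\mathbb R^2$, with $|\nabla\omega|\le\eta^2\omega$. Put $\rho=|F|$, $\mathcal K=-M\partial_xK$ and*
$$\mathcal D=C_1\int_\Sigma\omega|S|-\int_\Sigma\rho\,(\omega-\Pi^*\omega-\mathcal K^*\omega).$$
*The adjoint $\Pi^*$ is taken on $\mathbb R^2$, and $\mathcal K^*$ on $\Sigma$. For a suitable $C_1$ one has $\mathcal D\ge0$ and*
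$$\int\omega\Big((|f_2|-\eta\rho)_++|\rho-\Pi\rho-\mathcal K\rho|\Big)\le C_\eta\mathcal D.\tag{4.1}$$
*Moreover, for every forward $q$,*
$$|F(p-q)-F(p)|\le\big((1+\eta/8)^{\lceil|q|\rceil}-1\big)\rho(p)+e_q(p),\qquad\int\omega e_q\le C_\eta e^{\eta|q|/4}\mathcal D.\tag{4.2}$$

*Proof.* In this proof $C$ does not depend on $\eta$. Let $n=(n_1,n_2)=F/\rho$ on $\Sigma$, with $n$ a fixed unit vector where $\rho=0$. Put $n=0$ for $t>T$. A prime denotes evaluation at $p'$. Let $\vartheta=c\eta$, with $c$ small, and $\psi=(|n_2|-\vartheta)_+$. Define
$$
\begin{aligned}
D&=\iint_{\mathbb R^2\times\Sigma}\omega(p)\Pi(p-p')\rho'(1-n\cdot n'), & Y&=\int\omega\rho\psi^2,\\
G&=\iint_{\Sigma\times\Sigma}\omega(p)k_\eta(p-p')\rho'|n-n'|^2, & \mathfrak s&=\int\omega|S|,\\
Z&=\sup_{h}\int\omega\big(|F(\cdot-h)-F|-\eta\rho/8\big)_+ .
\end{aligned}
$$
The supremum is over forward $h$ with $|h|\le1$. All these quantities are finite. Note that $|n-n'|^2\le2(1-n\cdot n')$.

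*1. The basic identity.* We have $F=\Pi F+\mathcal KF+MS$. The scalar product with $n$ gives
$$\rho-\Pi\rho-\mathcal K\rho=-\int(\Pi+\mathcal K)(p,p')\rho'(1-n\cdot n')\,dp'+n\cdot MS.\tag{4.3}$$
Since $|\mathcal K|\le C\eta^{10}k_\eta$, integration against $\omega$ yields
$$D+\int\rho\,(\omega-\Pi^*\omega-\mathcal K^*\omega)\le C\mathfrak s+C\eta^{10}G.\tag{4.4}$$
It remains to bound $G$ in terms of $D$.

*2. The flux is small outside a set of small mass.* Let $\Psi(n)=\psi^2n_2/|n_2|$. Then
$$\Psi(n)\cdot f_2\ge\vartheta\rho\psi^2,\qquad|\Psi(n)-\Psi(n')|\le2(\psi'+|n-n'|)\,|n-n'|.$$
Take a probability density $\phi\in C_c^\infty(\{t>0\})$, and use the identity
$$\int\omega\,\Psi(n)\cdot\big(\phi*f_2-\phi*\Lambda^\circ f_1-\phi*Kf_1\big)=0.$$
In the first two terms, replace $\Psi(n)$ by $\Psi(n')$ under the convolution. By Lemma 4.1(2), the error is at most $C(\sqrt{YD}+D)$. After this replacement, the first term is at least $\vartheta Y/2$. The second is $O(\eta^2Y)$, because $\Lambda^\circ$ has mass zero. The third is $O(\eta^{10}(Y+G))$, because $\psi^2\le2\psi'^2+2|n-n'|^2$. Hence
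$$Y\le C\eta^{-2}(D+\eta^{10}G).\tag{4.5}$$

*3. Slow variation.* Divide $q$ into $\lceil|q|\rceil$ equal steps. The definition of $Z$ gives the pointwise inequality in (4.2), with
$$\int\omega e_q\le C\eta^{-1}e^{\eta|q|/4}Z.\tag{4.6}$$
Next apply Lemma 4.1(4) to $f_1$, and the triangle inequality to $f_2$. We get
$$|F(\cdot-h)-F|\le\mu^h*\big(|f_2|+\eta^{10}\rho+|S|\big),\qquad\int e^{\eta|q|}d\mu^h\le C.$$
Here $|f_2|\le2\vartheta\rho+\rho\psi^2/\vartheta$ and $\mu^h*\rho\le C\rho+\int e_q\,d\mu^h(q)$. If $C\vartheta\le\eta/8$, it follows that $Z\le C\vartheta\eta^{-1}Z+C(Y/\vartheta+\mathfrak s)$. For small $c$ we conclude that
$$Z\le C(\eta^{-1}Y+\mathfrak s).\tag{4.7}$$

*4. Long steps.* Let $G(q)=\int_\Sigma\omega(p)\rho(p-q)|n(p)-n(p-q)|^2dp$ and $m=\lceil|q|\rceil$. Divide $q$ into $m$ equal steps and use the Cauchy–Schwarz inequality. Then use (4.2) and (4.6) to move $\rho(p-q)$ to the beginning of each step. This gives
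$$G(q)\le Cm^2e^{\eta m/2}\big(G(q/m)+\eta^{-1}Z\big).$$
The integral of $G(h)$ over forward $h$ with $|h|\le1$ is at most $CD$. Therefore
$$G\le C\sum_mm^4e^{-\eta m/2}(D+\eta^{-1}Z)\le C\eta^{-6}(D+Z).$$

Together with (4.5) and (4.7), this gives $G\le C\eta^{-9}(D+\mathfrak s+\eta^{10}G)$. So $\eta^{10}G\le C\eta(D+\mathfrak s)$. By (4.4), we have $\mathcal D\ge D/2+\mathfrak s$ for large $C_1$. The conclusions follow from (4.3) and (4.5)–(4.7). ∎

### 4.3 Diagonalization

Let $a=(\mathsf A,\mathsf B)$ be a field of coefficients on $\Sigma$, and put $\mathbb A=\mathsf A-\mathsf B\partial_x$. We assume that
$$\mathcal Pz=z_t+(\mathbb Az)_x$$
is close to $\mathcal P^0$. For a large fixed integer $s_0$, define
$$\mathcal I(f,g)=\sum_{|\iota|\le s_0}\iint_{\Sigma^2}e^{-\eta|p-p'|}\big|\partial^\iota a_t(p)\otimes f(p')+\partial^\iota a_x(p)\otimes g(p')\big|,\qquad\mathcal I(z)=\mathcal I(z,\mathbb Az).$$

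**Lemma 4.3.** *Let $\eta$ be small, and then $\delta_0$ small. There are $\tilde{\mathbb A},\mathbb L,\mathbb L^{-1}\in\mathfrak A$ and kernels $K_j$ of norm at most $\eta^{10}$ such that*
$$\mathbb L\tilde{\mathbb A}\mathbb L^{-1}=\operatorname{diag}(\lambda_j+\Lambda_j^\circ+K_j).$$
*Up to $O(C_\eta\delta_0)$ in $\mathfrak A$, the operators $K_j,\mathbb L$ equal convolutions $K_j^0,\mathbb L^0$. One has $\hat K_j^0(0)=0$, and the rows of $\hat{\mathbb L}^0(0)$ are the $l_j$.*

*If $V$ is $\mathbb L$, $\mathbb L\tilde{\mathbb A}$ or a power of $\tilde{\mathbb A}$, and $\omega$ is as in Lemma 4.2, then*
$$\int\omega\big|(Vz)_t+(V\tilde{\mathbb A}z)_x\big|\le C\int\omega|\mathcal Pz|_{s_0}+C\sup\omega\,\big(\mathcal I(z)+\delta_0\|\mathcal Pz\|_{s_0}\big).\tag{4.8}$$
*The constant depends on $\eta$ and on the power.*

*Proof. 1. A damped operator.* Fix a probability density $\Theta\in C_c^\infty(\{t>0\})$ and a small $\kappa>0$. Let $P=\tau+\xi\mathsf A^*-\xi^2\mathsf B^*$ and $\varrho=\min(1,|\tau|+|\xi|)$. For $\operatorname{Re}\tau\ge0$ and $\xi\in i\mathbb R$,
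$$|(P+\kappa)^{-1}|\le C/(\kappa+\varrho^2),\qquad|\xi\mathsf B^*(P+\kappa)^{-1}|\le C/\kappa.$$
The first bound follows from (2.1), or from a Neumann series when $|\tau|\gg|\xi|+|\xi|^2$. The second follows from the energy identity. Since $\hat\Theta-1=O(\varrho)$, another Neumann series gives
$$|(P+\kappa\hat\Theta)^{-1}|\le\frac C{\kappa+\varrho^2}\quad\text{for }\operatorname{Re}\tau\ge-3\eta,\ \ |\operatorname{Re}\xi|\le3\eta,\tag{4.9}$$
where $\eta=c\kappa$ and $c$ is small and fixed.

Let $\mathcal G=(\mathcal P+\kappa\Theta)^{-1}$ be the causal inverse, and let $z=\mathcal GS$. Divide the symbol in (4.9) by $(1+\tau)^2(1+\xi)^2$ and invert the transform. Treating $\mathcal P-\mathcal P^0$ as a source and using Lemma 3.1, we find
$$|z|\le C_\eta k_{3\eta}*(|S|_4+\delta_0|z|_6)\le C_\eta k_{3\eta}*(|S|_9+\delta_0|z|).$$
Iteration and a further use of Lemma 3.1 give
$$|\mathcal GS|_i\le C_\eta k_{2\eta}*|S|_{i+9}.\tag{4.10}$$
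Thus the kernel of $\mathcal T=\kappa\mathcal G\Theta$ and its derivatives are bounded by $C_\eta k_{2\eta}$. A superscript $0$ will refer to constant coefficients. The operator $\mathcal T-\mathcal T^0=-\mathcal G(\mathcal P-\mathcal P^0)\mathcal T^0$ satisfies the same bounds with an extra factor $\delta_0$.

*2. A bounded flux.* Let $R(\xi)=\sum R_i\xi^i$ be an analytic matrix of eigenvectors of $\mathsf A^*-\xi\mathsf B^*$, where $R_0$ has columns $r_j$. Let $\phi$ be a spatial mollifier of large width, with mass one and vanishing moments of orders $1,\dots,30$. Then
$$\mathsf R=R_0+\sum_{i=1}^{30}R_i\,\partial_x^i\phi$$
is an invertible forward measure, and $\hat{\mathsf R}=R+O(\xi^{30})$. Put $\mathbb A_1=\mathsf R\operatorname{diag}(\lambda_j+\Lambda_j^\circ)\mathsf R^{-1}$.

By Lemma 4.1(3) and division by $\tau+\xi\lambda_j(\xi)$, there is an analytic matrix $y$ near the origin such that
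$$\mathsf A^*-\xi\mathsf B^*-\hat{\mathbb A}_1=yP+O(\xi^{30}).$$
Choose $\mathsf Y\in C_c^\infty(\{t>0\})$ with $\hat{\mathsf Y}=y+O(\varrho^{30})$, and define
$$\mathbb D=\mathbb A-\mathbb A_1-\mathsf Y\mathcal P,\qquad\tilde{\mathbb A}=\mathbb A_1+\mathbb D\mathcal T^{15}.$$
The symbol of $\mathbb D^0$ is $O(\varrho^{30})$ near the origin and grows polynomially. By (4.9), the symbol of $\mathbb D^0(\mathcal T^0)^{15}$ is bounded by $\kappa^{15}$ times a fixed rapidly decreasing function. Hence $\mathbb D\mathcal T^{15}$ is a kernel of norm at most $C\eta^{13}+C_\eta\delta_0$.

Since $z=\mathcal Tz+\mathcal G\mathcal Pz$, we also have
$$\mathbb Az-\tilde{\mathbb A}z=e:=\Big(\mathsf Y+\mathbb D\sum_{i=0}^{14}\mathcal T^i\mathcal G\Big)\mathcal Pz.\tag{4.11}$$
By (4.10), $\int\omega|e|_1\le C_\eta\int\omega|\mathcal Pz|_{s_0}$.

*3. Diagonalization.* In $\mathfrak A$, the operator $\mathsf R^{-1}\tilde{\mathbb A}\mathsf R$ is near the matrix $\operatorname{diag}(\lambda_j)$. Let $\mathsf P_j$ be its Riesz projection for a fixed circle around $\lambda_j$. It differs from the coordinate projection $\mathsf e_j$ by a kernel of norm $O(\eta^{13}+C_\eta\delta_0)$. As in [16], the operator $\sum\mathsf e_j\mathsf P_j$ is invertible and intertwines $\mathsf P_j$ with $\mathsf e_j$. We take
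$$\mathbb L=\Big(\sum_j\mathsf e_j\mathsf P_j\Big)\mathsf R^{-1}.$$
The stated values at the origin follow from $\hat{\mathbb D}^0(0)=0$.

*4. Commutators.* We claim that
$$\big\|[\partial_t,V]f+[\partial_x,V]g\big\|_0\le C\,\mathcal I(f,g).\tag{4.12}$$
For $\partial=\partial_t$ or $\partial_x$, we have $[\partial,\mathcal T]=-\mathcal G\partial_x(\partial\mathbb A)\mathcal T$. So $[\partial,\tilde{\mathbb A}]$ is a sum of terms $\mathcal O(\partial\mathbb A)\mathcal T^i$ with $i\ge1$. Here $\mathcal O:W^{s_0,1}\to L^1$ is bounded and is the same for both derivatives. The kernel bounds on $\mathcal T^i$ give (4.12) for $V=\tilde{\mathbb A}$.

The claim is trivial for convolutions. Moreover, $\mathcal I(Vf,Vg)\le C\|V\|\,\mathcal I(f,g)$ for $V\in\mathfrak A$. By the Leibniz rule, (4.12) is preserved under products, inverses and contour integrals of resolvents. This proves the claim.

Finally, (4.11) gives
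$$(Vz)_t+(V\tilde{\mathbb A}z)_x=V(\mathcal Pz-e_x)+[\partial_t,V]z+[\partial_x,V](\mathbb Az-e).$$
Since $\mathcal I(0,e)\le C\delta_0\|e\|_0$, we obtain (4.8). ∎

We now fix a small $\eta\ll\theta$. Constants $C$ may depend on it, but those implicit in $O(\eta)$ do not. Put
$$\zeta=\mathbb Lz,\qquad F_j=\big(\zeta_j,(\Lambda_j^\circ+K_j)\zeta_j\big),\qquad\rho_j=|F_j|.$$
Then $F_j$ satisfies the equations of Lemma 4.2. Its source $S_j$ is bounded by the right side of (4.8).

### 4.4 Interaction estimates

Let $\mathcal P'$ be a second operator close to $\mathcal P^0$. Define
$$\mathcal M(z)=\|\mathcal Pz\|_{s_0}+\mathcal I(z)+\|\mathcal P'z\|_{s_0+6},$$
$$\mathcal W(z,\tilde z)=\sum_{|\iota|,|\iota'|\le s_0+3}\iint_{\Sigma^2}e^{-\eta|p-p'|}\Big|\partial_p^\iota\partial_{p'}^{\iota'}\big(z(p)\otimes\tilde z(p')-\tilde z(p)\otimes z(p')\big)\Big|.$$

**Proposition 4.1.** *One has*
$$\sup_{t\le T}\int|z|_{s_0+3}\,dx\le C\mathcal M(z),\qquad\mathcal W(z,\tilde z)\le C\mathcal M(z)\mathcal M(\tilde z).$$

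*Proof.* Normalize $\mathcal M(z),\mathcal M(\tilde z)\le1$. We call a function *negligible* if its $L^1$ norm is at most $C$.

*1. The mass.* Take $\omega=1$ in Lemma 4.2. Then $\mathcal K^*\omega=0$ and $\mathcal D\le C$. By (4.1), the function $\bar\rho_j=\gamma M\rho_j$ satisfies
$$\partial_t\bar\rho_j+\partial_x\big(\lambda_j\bar\rho_j+\gamma M(\Lambda_j^\circ+K_j)\rho_j\big)=\text{negligible}.$$
Hence $\int\bar\rho_j\,dx\le C$ and $\int_{t-1}^t\int\rho_j\le C$ for every $t\le T$.

By (4.2), both $\bar\rho_j-\rho_j$ and $(\Lambda_j^\circ+K_j)\rho_j$ are $O(\eta)\rho_j$ up to negligible terms. So the flux of $\bar\rho_j$ is $(\lambda_j+O(\eta))\bar\rho_j$, up to a negligible term.

*2. Different families.* Let $i\ne j$, and let $\Omega$ be a primitive of $e^{-\eta|x|/2}$. For a fixed time shift $\sigma$, differentiate
$$\iint\Omega(x-x')\,\bar\rho_i(t,x)\,\bar{\tilde\rho}_j(t-\sigma,x')\,dx\,dx'.$$
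This potential is bounded, and the two speeds are separated. We obtain
$$\iiint e^{-\eta|x-x'|/2}\,\bar\rho_i(t,x)\,\bar{\tilde\rho}_j(t-\sigma,x')\,dx\,dx'\,dt\le C.$$
Integrate against $e^{-\eta|\sigma|/2}$ and use step 1. The result is
$$\iint e^{-\eta|p-p'|}\rho_i(p)\tilde\rho_j(p')\le C.$$

*3. One family.* Let
$$W(p,p')=F_j(p)\otimes\tilde F_j(p')-\tilde F_j(p)\otimes F_j(p').$$
This $2\times2$ matrix satisfies $W(p',p)=-W(p,p')^T$. For fixed $p'$, its rows satisfy the assumptions of Lemma 4.2. We use the weight
$$\omega(p)=(\omega_0-\gamma^{-1}\omega_0')(t-t'),\qquad\omega_0(\sigma)=1/\cosh(\eta^2\sigma/4).$$
Then $\mathcal K^*\omega=0$, and Lemma 4.1(1) gives $\omega-\Pi^*\omega=-\gamma^{-1}\omega_0'(t-t')$. This function is odd under the exchange of $p$ and $p'$, whereas $|W|$ is even. Its contribution therefore cancels on integration in $p'$. By step 1, $\int\mathcal D\,dp'\le C$.

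Thus (4.1) and (4.2) hold for $W$ in the variable $p$, with errors integrable in $(p,p')$ against $\omega$. By symmetry they also hold in $p'$. In particular, all entries other than $W_{11}$ are $O(\eta)|W|$, up to such errors.

Suppose $|p-p'|\le1$, and let $o,o'$ range over the unit disc centred at $p-(3,0)$. Use (4.2) in each variable to compare $W(o,o')$ with $W(p,p')$ and with $W(p',p)$. Then average over $o,o'$. Since $W_{11}$ is antisymmetric, it too is $O(\eta)|W|$ up to an integrable error. Consequently
$$\iint_{|p-p'|\le1}|W|\le C.$$

For general $p,p'$ we may assume $t\le t'$. The region $t\ge T-1$ is controlled by step 1. Elsewhere, the points $o\in\Sigma$ that are later than $p$ and satisfy $|o-p'|\le1$ form a set of measure at least $c$. For these points (4.2) gives
$$|W(p,p')|\le Ce^{\eta|p-p'|/8}|W(o,p')|+e_{o-p}(o,p').$$
Averaging over $o$, we obtain $\iint e^{-\eta|p-p'|}|W|\le C$.

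*4. Derivatives.* Apply $\mathbb L^{-1}$. Step 1 gives $\int_{t-1}^t\int|z|\le C$, and steps 2 and 3 bound the undifferentiated term of $\mathcal W$. Lemma 3.1 for $\mathcal P'$ now gives the first assertion. For the second, apply that lemma to the antisymmetric product, first in $p$ and then in $p'$. The source terms are controlled by the first assertion. ∎

## 5 Estimates on the half line

### 5.1 The linearization at the layer

We use the conjugation lemma of [20]. Suppose $\mathbb M(x,\tau)$ is analytic in $\tau$ and converges exponentially to $\mathbb M(\tau)$ as $x\to\infty$, locally uniformly in $\tau$. Then, near each $\tau_0$, an invertible change of variables $I+O(e^{-cx})$, analytic in $\tau$, reduces $Y'=\mathbb M(x,\tau)Y$ to $Y'=\mathbb M(\tau)Y$.

**Lemma 5.1.** *There are integers $m,s$ with the following property. For each $R_1$ there is a bounded function $\mathfrak w(x)$, tending to $0$ at infinity, such that*
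$$\iint_{x<R_1}|\partial_t^mz|\le\iint\mathfrak w\,|\bar{\mathcal P}z|_s+C_{R_1}\|\mathcal Bz(\cdot,0)\|_{W^{s,1}}$$
*for all smooth $z$ that have integrable derivatives and vanish for $t\le-3$.*

*Proof.* Let $\operatorname{Re}\tau\ge0$, $\tau\ne0$. We first show that the problem $(\tau-\mathcal L)Z=G$, $\mathcal BZ(0)=0$, is uniquely solvable, and that
$$\|Z\|_{H^i}\le C(|\tau|+|\tau|^{-1})^{i'}\|G\|_{H^{i'}},\qquad i'=i'(i).\tag{5.1}$$

In cases (a)–(c) the equation is a first order system for $(Z,Z_2')$, affine in $\tau$. In case (d) we eliminate $Z_1$. Since $b+\tau^{-1}A_{21}E_1^{-1}A_{12}$ is invertible, we get a constant coefficient system for $(Z_2,Z_2')$, rational in $\tau$.

By (2.1), the limit matrix has no imaginary eigenvalue. For large real $\tau$, it has $2r$ eigenvalues of order $\sqrt\tau$, half of them stable. If $\alpha\ne0$, it has $N-r$ further eigenvalues asymptotic to $-\tau/\alpha^*$. So the stable dimension always equals the number of boundary conditions. Hypothesis 4(1) gives solvability, analyticity in $\tau$, and (5.1) on compact sets.

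Near $\tau=0$, conjugate the system to constant coefficients. By the Łojasiewicz inequality, the eigenvalues stay at distance at least $c|\tau|^{C}$ from $i\mathbb R$. The constants in the exponential dichotomy are therefore polynomial in $|\tau|^{-1}$. The stable projection is meromorphic in a root of $\tau$, and so is its composition with the boundary matrix. Some maximal minor of this composition is not identically zero, so its modulus is at least $c|\tau|^C$. This gives (5.1) near $0$.

For large $|\tau|$, apply Lemma 3.1 to $e^{\tau t}Z$ on $t\le0$. It gives
$$|\tau|\,\|Z\|_{L^2}\le C\|Z\|_{L^2}+C|\tau|^4\|G\|_{H^4}.$$
The same lemma bounds the derivatives. This proves (5.1).

Now lift the boundary data, extend the source past $T$ by reflection, and split it by a partition of unity. It suffices to treat a source $S$ supported in $[0,2]\times[y,y+2]$. Its Laplace transform in time decays as fast as its regularity allows. In the inversion formula for $\partial_t^mz$, move the contour to $i\mathbb R$ and integrate by parts twice. For large $m$ and $s$ this is justified by (5.1), since $\partial_\tau(\tau-\mathcal L)^{-1}=-(\tau-\mathcal L)^{-2}$. Together with (3.2), this gives
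$$\|\partial_t^mz(t)\|_{L^2(0,R_1)}\le C\min\big\{(1+t)^{-2},\,e^{Ct+R_1-y}\big\}\|S\|_s .$$
The time integral of the minimum is bounded and tends to $0$ as $y\to\infty$. ∎

Fix a probability density $\varphi\in C_c^\infty(1,2)$, and put
$$\langle Z\rangle_R=\frac1R\int\varphi(x/R)Z\,dx,\qquad\Gamma_R(Z)=\sum_{\lambda_j<0}|l_j\langle Z\rangle_R|.$$

**Lemma 5.2.** *There are $C_0,R_0$ such that, for all $L\ge1$, $R\ge R_0$ and $\epsilon>0$, one can find $R_1,C$ for which every smooth $Z$ satisfies*
$$\int_0^L|Z|\le C_0L\,\Gamma_R(Z)+\epsilon\int_0^{R_1}\frac{|Z|}{(1+x)^{3/2}}+C\big(\|\mathcal LZ\|_{W^{1,1}(0,R_1)}+|\mathcal BZ(0)|\big).$$

*Proof.* The equation $\mathcal LZ=G$ implies a regular first order system for $(Z,Z_2')$. In case (d), this is seen by differentiating the first row and inverting $A_{12}b^{-1}A_{21}$. The source then involves $G$ and $G'$. After subtracting a particular solution and using linear algebra, it suffices to consider the finite dimensional space
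$$\mathcal Z=\{Z:\mathcal LZ=0,\ \mathcal BZ(0)=0\}.$$

By the conjugation lemma and (2.2), an element of $\mathcal Z$ with $\int_0^\infty(1+x)^{-3/2}|Z|<\infty$ has a limit $Z_\infty$. On this subspace, Hypothesis 4(2) gives $\sup|Z|\le C\sum_{\lambda_j<0}|l_jZ_\infty|$. Hence $\sup|Z|\le\frac12C_0\Gamma_R(Z)$ for a suitable $C_0$ and all large $R$.

Suppose the assertion fails on $\mathcal Z$ along a sequence $R_1\to\infty$. Normalize $\int_0^L|Z|=1$ and pass to a limit. The limit belongs to the subspace above and satisfies $C_0L\,\Gamma_R(Z)\le1$. This is a contradiction. ∎

### 5.2 Extension to the line

We consider smooth compatible data for which all the quantities
$$[u_0,g]_s=|u_0(0)-\bar U(0)|+\|u_0'-\bar U'\|_{W^{s,1}}+\|g'\|_{W^{s,1}}$$
are finite.

To make the set of data convex, we use a slightly more general problem. Let $\chi_0(t)$ be smooth, equal to $1$ for $t\le-1$ and to $0$ for $t\ge-1/2$. Consider
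$$\mathcal N(u)=\chi_0\mathcal N(u_0)+H,\qquad\mathcal Bu(t,0)=g(t),\qquad u=u_0\ \text{ for }t\le-1.\tag{5.2}$$
Here $H$ is smooth and supported in $-1\le t\le0$, and $g=\mathcal Bu_0(0)$ for $t\le-1$.

Problem (1.1) takes this form if we extend $u$ to $t<0$ by Borel's series for the derivatives $\partial_t^iu(0)$. We use a fixed cutoff in the first terms, and cutoffs that make the tail arbitrarily small. After increasing $s$, the size of $(u_0,g,H)$ is bounded by that of the original data. The same is true, locally in $x$, for differences of data.

Let $\delta=[u_0,g]_s+\|H\|_s$, with $s$ large. By (3.3), the functions $u_t$, $u_x-\bar U'$ and their derivatives are integrable on bounded time intervals.

Let $\check z$ denote Seeley's extension of $z$ in $x$, chosen to vanish for $x\le-1$ and to use only values on $[0,1]$. Put
$$u^e=u^*+(u-\bar U)\check{\ },\qquad v=u^e_x,\qquad w=u^e_t=(u_t)\check{\ }.$$
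Let $\nu>0$ be small. For a large fixed $j_*$, assume that
$$|u-\bar U|_{j_*}+|u_x-\bar U'|_{j_*}\le\nu\qquad\text{for }t\le T.\tag{5.3}$$

The gradient $v$ contains a layer that persists for all time. We remove it by solving a steady equation. Let $\chi_2(x)$ be smooth, equal to $1$ for $x\le1$ and to $0$ for $x\ge2$. Set
$$h=\chi_2\big(w+\mathbb A[u^e]v\big)+(1-\chi_2)\big(\mathbb A[u^e]v-\mathbb A[u]u_x\big).$$
Then $h=0$ for $x\le-1$, and
$$w+\mathbb A[u^e]v-h=(1-\chi_2)\mathcal N(u),\qquad|h|_i\le C\nu e^{-3\theta x},\qquad|h_t|_i\le Ce^{-3\theta x}|w|_{i+2}.\tag{5.4}$$

For $\sigma=\theta$ or $\theta/2$, the operator $\mathsf A^*-\mathsf B^*\partial_x$ is an isomorphism
$$e^{-\sigma x}(H^i\times H^{i+1})\to e^{-\sigma x}(H^i\times H^i).$$
In case (d), the target is $e^{-\sigma x}(H^{i+1}\times H^i)$. Indeed, the symbol is invertible on $\operatorname{Re}\xi=-\sigma$, and block elimination gives these orders at infinity. The same holds for the small perturbation $\mathbb A[u^e]$ at each time.

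Let $v^0=\mathbb A[u^e]^{-1}h$. For $x\le-1$, it is an exponential polynomial whose exponents have nonnegative real part. By (2.2), it is bounded there by its norm on $[-2,-1]$. The same applies to
$$v_t^0=\mathbb A[u^e]^{-1}\big(h_t-\mathbb A[u^e]_tv^0\big),$$
which we estimate with $\sigma=\theta/2$, and to higher time derivatives.

If the boundary is characteristic, $v^0$ need not decay on the left. We therefore add a small drift there. Let $\chi(x)$ be smooth and nonnegative, equal to $1$ for $x\le-2$ and to $0$ for $x\ge-1$. Define
$$\mathbb A=\mathbb A[u^e]+\nu\chi\mathsf B^*,\qquad v^b=v^0\exp\Big(-\nu\int_x^0\chi\Big).$$
Then $\mathbb Av^b=h$, while $\mathbb A=\mathbb A[u^e]$ on functions supported in $x\ge-1$. The preceding bounds give
$$|v^b|_i\le C\nu e^{-\theta x_+},\qquad\|v_t^b\|_i\le\frac C\nu\iint e^{-\theta x/2}|w|_{i'},\qquad i'=i'(i).\tag{5.5}$$
For $t\le-1$ we also have $\int|v^b|_i\,dx\le C\delta/\nu$.

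Let $\chi_1(t)$ be smooth, equal to $0$ for $t\le-3$ and to $1$ for $t\ge-2$. Put $v^\sharp=\chi_1(v-v^b)$. By (5.4),
$$\mathbb Av^\sharp=-w\qquad\text{for }t\ge0.\tag{5.6}$$

Let $\mathbb A'(z)$ be the derivative of $\mathbb A[\,\cdot\,]$ at $u^e$ in the direction $z$. Define
$$Q(z,y)=\mathbb A'(z)y-\mathbb A'(y)z,\qquad\mathcal Pz=z_t+(\mathbb Az)_x,\qquad\mathcal P'z=\mathcal Pz+Q(z,v^\sharp).$$
Both operators are close to $\mathcal P^0$, with $\delta_0=C\nu$. We apply Section 4 to them, and write
$$\mathcal J(z)=\mathcal I(z)+\|Q(z,v^\sharp)\|_{s_0}.$$

### 5.3 The estimate near the boundary

Let $z$ be smooth on the half line, with integrable derivatives, and zero for $t\le-2$. For a large fixed $s_1$, with $s_0\ll s_1\ll j_*$, put
$$d(z)=\|\mathcal P_uz\|_{s_1}+\|\mathcal Bz(\cdot,0)\|_{W^{s_1,1}},\qquad X(z)=\iint e^{-\eta x/2}|z|.$$
By Lemma 3.1, the corresponding weighted integrals of the derivatives we use are at most $C(X+d)$.

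For $x\ge-1$ we have $\mathcal P_{u^e}=\mathcal P+Q(\cdot,v)$. The coefficients of $\mathcal P_{u^e}-\mathcal P_u$ decay exponentially. Together with (5.5), this gives
$$|\mathcal P'\check z|_i\le\mathbf 1_{x>0}|\mathcal P_uz|_i+Ce^{-\theta|x|}|\check z|_{i+2},\qquad\mathcal M(\check z)\le C\big(X(z)+d(z)+\mathcal J(\check z)\big).\tag{5.7}$$
The coefficient of $X$ is not small, so $X$ needs a separate estimate.

**Proposition 5.1.** *For small $\nu$, one has $X(z)\le C\big(d(z)+\mathcal J(\check z)\big)$, with $C$ independent of $\nu$.*

*Proof.* Put $\mathfrak d=d+\mathcal J+\nu X$. It suffices to prove $X\le C\mathfrak d$. Let $\zeta_j,\rho_j,S_j$ be associated with $\check z$.

*1. Averages at distance $R$.* For weights $\omega(x)$ as in Lemma 4.2, estimates (4.8) and (5.7) give
$$\int\omega|S_j|\le C\omega(0)X+C\mathfrak d\sup\omega.\tag{5.8}$$
Let $R$ be large, with $R\le c/\nu$. We choose
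$$\omega=e^{-x_+/R}\quad\text{if }\lambda_j>0,\qquad\omega=\frac1{\eta^2R}+1-e^{-x_+/R}\quad\text{if }\lambda_j\le0 .$$

Let $\varpi$ be the $x$-marginal of $\Pi-M\partial_xK_j^0$. It has mass $1$ and mean $\lambda_j/\gamma$, because $\hat\Lambda^\circ_j(0)=\hat K_j^0(0)=0$. Its second moment $\sigma_j$ is positive, since it differs from that of $\Pi$ by $O(\eta^9)$. Thus
$$\int e^{-x/R}\varpi\,dx=1-\frac{\lambda_j}{\gamma R}+\frac{\sigma_j}{2R^2}+O(R^{-3}).$$
Let $m_j=1$ if $\lambda_j\ne0$, and $m_j=2$ if $\lambda_j=0$. It follows that
$$\omega-\Pi^*\omega-\mathcal K^*\omega\ge\frac c{R^{m_j}}e^{-x/R}\mathbf 1_{x>0}-\frac CR\big(e^{-\eta|x|/2}+e^{-\eta(T-t)}\big).$$
The two errors come from the corner of $\omega$ at $0$ and from the restriction to $t\le T$. The contribution of $K_j-K_j^0$ on $x>0$ is $O(\nu R^{-1}e^{-x/R})$ and has been absorbed.

By (5.7) and Proposition 4.1, the integral of the errors against $\rho_j$ is at most $C(X+\mathfrak d)/R$. So the inequality $\mathcal D\ge0$ and (5.8) give
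$$\frac1R\iint_{x>0}e^{-x/R}\rho_j\le
\begin{cases}CX/R+C\mathfrak d,&\lambda_j<0,\\ CX+CR\mathfrak d,&\lambda_j\ge0.\end{cases}\tag{5.9}$$
Applying $\mathbb L^{-1}$ and Lemma 3.1, we obtain
$$\frac1R\iint e^{-x/R}|z|_i\le CX+CR\,\mathfrak d.\tag{5.10}$$

*2. Waves that move towards the boundary.* We claim that
$$\int\Gamma_R(z(t))\,dt\le CX/R+C_R\mathfrak d.\tag{5.11}$$
By (5.9), this holds with $\zeta_j$ in place of $l_jz$. Up to an error $C_R\mathfrak d$, we may replace $\zeta_j$ by $\mathbb L_j^0\check z$. This is a convolution of $\check z$ with a measure of mass $l_j$.

By (5.10), a spatial shift by $y$ changes $\langle\check z\rangle_R$ in $L^1(dt)$ by at most $C|y|e^{|y|/R}(X/R+\mathfrak d)$. For time shifts, use $z_t=\mathcal Lz+\bar{\mathcal P}z$ and integrate by parts in $x$. This gives
$$\int|\langle z_t\rangle_R|\,dt\le CX/R+C_R\mathfrak d.$$
Integrating these two bounds against $|\mathbb L_j^0|$ proves (5.11).

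*3. Near the boundary, $z$ is almost steady.* Fix $R_1$, and apply Lemma 5.1 to $e^{-x/R_2}z$. We get
$$\iint_{x<R_1}|\partial_t^mz|\le\frac C{R_2}\iint\mathfrak w\,e^{-x/R_2}|z|_{s+1}+C_{R_1,R_2}\mathfrak d\qquad(R_2\ge R_1),$$
with $m,s$ as in that lemma. Split the integral at a point $R_3$ and use (5.10) at the scales $R_2$ and $R_3$. The coefficient of $X$ is at most
$$C\sup_{x>R_3}\mathfrak w+C(R_3/R_2)\sup\mathfrak w.$$
It is arbitrarily small if we choose first $R_3$ and then $R_2$.

Now interpolate in $t$, and then in $x$, against (5.10). For every $\epsilon_1>0$ and all sufficiently small $\nu$, we obtain
$$\iint_{x<R_1}(|z_t|+|z_{tx}|)\le\epsilon_1X+C\mathfrak d.$$
Since $\mathcal Lz=z_t-\bar{\mathcal P}z$, it follows that
$$\int\|\mathcal Lz\|_{W^{1,1}(0,R_1)}\,dt\le\epsilon_1X+C\mathfrak d.\tag{5.12}$$

*4. Conclusion.* By (5.10), used at one fixed scale and at dyadic scales respectively,
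$$X\le\iint_{x<L}|z|+Ce^{-\eta L/4}(X+\mathfrak d),\qquad\iint_{x<R_1}\frac{|z|}{(1+x)^{3/2}}\le CX+C_{R_1}\mathfrak d.$$
Integrate Lemma 5.2 in time, and insert (5.11) and (5.12). We find
$$X\le\big(Ce^{-\eta L/4}+CL/R+C\epsilon+C_{L,R,\epsilon}\,\epsilon_1\big)X+C'\mathfrak d.$$
Choose $L$, $R$, $\epsilon$, $\epsilon_1$ in this order, so that the coefficient of $X$ is below $1/2$. Only finitely many scales have been used, so the condition that they be at most $c/\nu$ holds for all small $\nu$. ∎

### 5.4 The nonlinear estimate

In addition to (5.3), assume that
$$\mathcal M(w)+\mathcal M(v^\sharp)\le\nu.\tag{5.13}$$
We estimate $\mathcal J(y)$ for $y=\check z$ and for $y=v^\sharp$.

Since $Q$ is antisymmetric, the trace inequality on the diagonal $p=p'$ gives
$$\|Q(y,v^\sharp)\|_{s_0}\le C\mathcal W(y,v^\sharp).$$

In $\mathcal I(y)$, the region $\min(t,t')\le0$ contributes at most $C\nu\mathcal M(y)$. In the remaining region we use the chain rule. Apart from the term $\nu\chi'\mathsf B^*$, the functions $a_t$ and $a_x$ are the images of $w$ and $v=v^\sharp+v^b$ under the same first order operator. By (5.6),
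$$
\begin{aligned}
w(p)\otimes y(p')+v^\sharp(p)\otimes\mathbb Ay(p')={}&\big[w(p)\otimes y(p')-y(p)\otimes w(p')\big]\\
&+\mathbb A_{p'}\big[v^\sharp(p)\otimes y(p')-y(p)\otimes v^\sharp(p')\big].
\end{aligned}
$$
Both brackets are controlled by Proposition 4.1. The terms with $v^b$ and $\chi'$ are small and decay on the right, by (5.5). Therefore
$$\mathcal J(y)\le C\nu\mathcal M(y)+C\nu\iint_{t\ge0}e^{-\eta x_+}|\mathbb Ay|.\tag{5.14}$$

For $y=\check z$, the last integral is at most $C(X+d)$. Combine (5.7), (5.14) and Proposition 5.1. For small $\nu$ we obtain the linear estimate
$$\mathcal M(\check z)+X(z)\le C\,d(z).\tag{5.15}$$
Taking $z=u_t$ gives $\mathcal M(w)+X(u_t)\le C\delta$.

For $y=v^\sharp$, the last integral in (5.14) is at most $CX(u_t)$, by (5.6). Moreover,
$$\mathcal P'v^\sharp=\mathcal Pv^\sharp=\chi_1'(v-v^b)-\chi_1v_t^b+\chi_1\big((1-\chi_2)\mathcal N(u)\big)_x .$$
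By (5.5) and (5.14), we get $\mathcal M(v^\sharp)\le C\delta/\nu$. Integrating $v^b_t$ in time also gives $\sup_t\int|v^b|_{s_0}dx\le C\delta/\nu$.

We now fix $\nu$. We have shown that $\sup_t\int|v|_{s_0}dx\le C\delta$. The limit of $u$ at $x=\infty$ does not depend on $t$, so $|u-\bar U|\le C\delta$.

The difference $u-\bar U$ solves a linear equation with source and boundary data of size $O(\delta)$. Its coefficients depend on $(x,u,u_x)$, and those of the first block row depend only on $(x,u)$. By (5.3), the operator is $C\nu$-close of order $j_*$. Lemma 3.1 then bounds the left side of (5.3) by $C\delta$.

For $\delta\ll\nu^2$, both (5.3) and (5.13) have been improved. They hold at $T=-1$, and their left sides are continuous in $T$. So the solution is global and the estimates hold for all $T$.

**Theorem 5.1.** *Assume Hypotheses 1–4, let $\varepsilon=1$, and fix an integer $j$. There are $s$ and $\delta_1,c,C,\bar\lambda>0$ such that, if $\delta=[u_0,g]_s\le\delta_1$, the solution of (1.1) is global and*
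$$\sup|u-\bar U|+\sup_{t}\int\big(|u_t|_j+|u_x-\bar U'|_j\big)dx+\int_0^\infty\!\!\int e^{-cx}|u_t|_j\,dx\,dt\le C\delta.\tag{5.16}$$
*For two such solutions and any interval $I$, put $\omega(x)=e^{-c(\operatorname{dist}(x,I)-\bar\lambda t)_+}$. Then*
$$\int_I|u-\tilde u|(t)\,dx\le C\int\omega\,|u_0-\tilde u_0|_s\,dx+C\omega(0)\int_0^t|g-\tilde g|_s\,dt'.\tag{5.17}$$

*Proof.* Estimate (5.16) was proved above, on taking $s_0\ge j$.

For (5.17), join the two data of (5.2) by a segment, and differentiate the solution along it. Cut off the derivative for $t\le-1$, so that it vanishes for $t\le-2$. Split its source into pieces supported in unit intervals of $x$, and treat the boundary data as a piece at $x=0$. Bound the contribution of each piece by the smaller of the estimates given by (5.15) and (3.3). Summing, and integrating along the segment, gives (5.17). ∎

**Remark 5.1.** If $\mathcal L$ has an eigenvalue with positive real part, then (5.17) fails, as one sees by differentiating it at $\bar U$. So a spectral hypothesis is necessary.

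**Remark 5.2.** The proof also applies on the whole line, with $\bar U=u^*$. One takes $h=v^b=\chi=0$ and omits $X$. Applying (5.15) to $u_x$, cut off in time, gives the further bound $\sup_t\int|u_x|_1dx\le C\|u_0'\|_{W^{s,1}}$.

## 6 The hyperbolic limit

Let $u_0,g$ be BV functions on $(0,\infty)$. Extend $u_0-u^*$ and $g-\bar g$ by zero, and let $\delta$ be the sum of the total variations of these extensions. Let $J_\varepsilon$ be convolution with $\varepsilon^{-1}\varphi(\cdot/\varepsilon)$, where $\varphi\in C_c^\infty(1,2)$ is a probability density. In (1.1) we take
$$u_0^\varepsilon=\bar U(\cdot/\varepsilon)+J_\varepsilon(u_0-u^*),\qquad g^\varepsilon=\bar g+J_\varepsilon(g-\bar g).\tag{6.1}$$
These data are compatible. After rescaling to $\varepsilon=1$, their size $[\,\cdot\,]_s$ is at most $C\delta$. So Theorem 5.1 applies for every $\varepsilon$.

### 6.1 Limit semigroups

By (5.16) and Helly's theorem, every sequence $\varepsilon\to0$ has a subsequence along which the solutions converge for a countable dense set of small data. By (5.17), they then converge for all small data, in $L^1_{\rm loc}$ and locally uniformly in $t$. Denote the limit by $S_t(u_0,g)$.

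The limit is Lipschitz in time and in the data, and it has propagation speed at most $\bar\lambda$. For data in a smaller ball,
$$S_{t+h}(u_0,g)=S_h\big(S_t(u_0,g),g(t+\cdot)\big).$$
To see this, restart the viscous solution at time $t$. Its data are compatible, and they are small by (5.16) with a large $j$. Compare it by (5.17) with the solution issuing from the smoothed limit. In the original variables, the undifferentiated terms tend to zero and the differentiated terms are $O(\varepsilon)$.

The same construction applies on the line. By (3.2), applied to the difference of two viscous solutions, the two limits agree in the domain of determinacy of any interior interval on which their data agree.

### 6.2 Riemann data

Let $u_0,g$ be constant. Then $u^\varepsilon(t,x)=u(t/\varepsilon,x/\varepsilon)$ for a single solution $u$. With the notation of Section 5, put $v_i=\tilde{\mathbb A}^iv^\sharp$ for $i\ge0$. By (4.8) and Proposition 4.1,
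$$\partial_tv_i+\partial_xv_{i+1}\in L^1(\mathbb R^2),\qquad\sup_t\|v_i(t)\|_{L^1}<\infty.$$
Let $c_i$ be the integral of the first expression over $\mathbb R^2$.

Along a subsequence, the functions $\varepsilon^{-1}v_i(t/\varepsilon,x/\varepsilon)$ converge weakly to measures $\mu_i(t)$. These are supported in $0\le x\le\bar\lambda t$, by (3.3) and the exponential decay of $v^b$ on both sides. They satisfy
$$\partial_t\mu_i+\partial_x\mu_{i+1}=c_i\,\delta_{(0,0)}.$$
Induction on $k$ gives
$$\int x^k\,d\mu_i(t)=t^kc_{i+k}.$$
A compactly supported measure is determined by its moments. Hence $\mu_0$ does not depend on the subsequence, and it is self-similar.

On $x>0$, the measure $\mu_0$ is the derivative of the hyperbolic limit, because $\bar U'$ and $v^b$ concentrate at $x=0$. So the whole family converges to a function of $x/t$. The same argument applies to Riemann data on the line.

### 6.3 General data

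Let $S,S'$ be two limit semigroups. We claim that, for all small data,
$$\|S_h(u_0,g)-S'_h(u_0,g)\|_{L^1}=o(h).\tag{6.2}$$

Given $\epsilon>0$, choose $0=x_0<\dots<x_n<x_{n+1}=\infty$ so that the variation $\epsilon_i$ of $u_0$ on each $(x_i,x_{i+1})$ is at most $\epsilon$.

On $|x-x_i|\le\bar\lambda h$, the local Lipschitz estimate shows that both solutions are within $o(h)$ of the solution with the corresponding Riemann data. By Section 6.2, that solution is the same for $S$ and $S'$.

On each remaining interval, use the Cauchy problem whose datum is $u_0|_{(x_i,x_{i+1})}$ extended by constants. Let $\bar u=u_0(x_i+)$. Remark 5.2 gives $\|u_x^\varepsilon\|_{L^1}+\varepsilon\|u^\varepsilon_{xx}\|_{L^1}\le C\epsilon_i$, and hence $|u^\varepsilon-\bar u|+\varepsilon|u_x^\varepsilon|\le C\epsilon_i$. Consequently
$$\big\|u^\varepsilon_t+\mathsf A(\bar u,0)u_x^\varepsilon-\varepsilon\mathsf B(\bar u)u^\varepsilon_{xx}\big\|_{L^1(dx)}\le C\epsilon_i^2.$$
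At time $h$, both limits are therefore within $Ch\epsilon_i^2$ of the solution of the frozen linear hyperbolic system. Since $\sum\epsilon_i^2\le C\epsilon$, this proves (6.2).

The map $t\mapsto S_{T-t}\big(S'_t(u_0,g),g(t+\cdot)\big)$ is Lipschitz in $L^1$. By (6.2), its right derivative vanishes. Hence it is constant, and $S=S'$.

### 6.4 The boundary trace

Suppose that (1.1) is equivalent to
$$G(u)_t+f(u)_x=\varepsilon(D(u)u_x)_x,\qquad DG\ \text{invertible}.\tag{6.3}$$
Put $U^\varepsilon(t,y)=u^\varepsilon(t,\varepsilon y)$. By the last term in (5.16), these functions have uniformly bounded variation in $t$, with values in $C^3_{\rm loc}$.

A subsequence converges in $C^2_{\rm loc}$ for almost every $t$. The limit $U(t,\cdot)$ is a steady solution of bounded variation, with $\mathcal BU(t,0)=g(t)$. Its flux $f(U)-D(U)U_y$ is constant in $y$, and so equals $f(U(t,\infty))$.

Thus the viscous flux at $x=0$ converges boundedly to $f(U(t,\infty))$. Pass to the limit in the weak form of (6.3), with test functions that need not vanish at the boundary. This identifies that flux with $f(u(t,0+))$.

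We have proved the main result.

**Theorem 6.1.** *Assume Hypotheses 1–4; the fourth is automatic when $\bar U$ is constant. There are $\delta_2,C>0$ such that the following holds for $\delta\le\delta_2$.*

1. *For every $\varepsilon>0$, problem (1.1), (6.1) has a unique global smooth solution with bounded derivatives. For all $t,t'\ge0$, and for any second solution $\tilde u^\varepsilon$ of the same kind,*
$$\|u^\varepsilon(t)-\bar U(\cdot/\varepsilon)\|_{L^\infty}+\operatorname{TotVar}\{u^\varepsilon(t)-\bar U(\cdot/\varepsilon)\}\le C\delta,$$
$$\|u^\varepsilon(t')-\tilde u^\varepsilon(t)\|_{L^1}\le C\big(\|u_0-\tilde u_0\|_{L^1}+\|g-\tilde g\|_{L^1(0,t)}+\delta|t-t'|\big).$$

2. *As $\varepsilon\to0^+$, the whole family $u^\varepsilon$ converges in $C([0,T];L^1_{\rm loc}[0,\infty))$ for every $T$. The limits form an $L^1$-Lipschitz semigroup with finite propagation speed. If $u_0$ and $g$ are constant, the limit is a function of $x/t$.*

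3. *In the conservative case (6.3), the limit $u$ is a weak solution of $G(u)_t+f(u)_x=0$. For almost every $t$ there is a layer $U$ such that*
$$D(U)U'=f(U)-f(u(t,0+)),\qquad\mathcal BU(0)=g(t),\qquad\|U-\bar U\|_{L^\infty}+\operatorname{TotVar}\{U-\bar U\}\le C\delta.$$
*If no $\lambda_j$ vanishes, then $f$ is injective near $u^*$, and so $U(\infty)=u(t,0+)$.*

By Section 2.3, Theorem 6.1 applies with no spectral assumption to the Navier–Stokes–Fourier equations near any constant inflow, outflow or wall state.
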